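\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\title{Groups definable in the real exponential field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\A}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\maketitle

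\begin{abstract}
We show that every definably connected group in the real exponential field, or in any model of its theory, has a definable finite-to-one map to an explicit subquotient of an algebraic group which is a homomorphism up to finitely many central errors. This classifies these groups up to definable local isomorphism. Over $\R$, a connected group with a definable analytic embedding in affine space is isogenous to such a subquotient. These results extend the theorems of Hrushovski and Pillay on Nash groups. Quotients are unavoidable, already for commutative groups of dimension two. A local version also holds for restricted sine, power and Weierstrass functions. It fails for the dilogarithm, where $K_2$ of an elliptic curve produces new groups.
\end{abstract}

\section{Introduction and preliminaries}

The real exponential field $\R_{\exp}$ is the basic example of a tame geometry going beyond the semialgebraic one. Its theory $T_{\exp}$ is o-minimal \cite{Wilkie}, so its definable groups are Lie groups \cite{Pillay}. In the semialgebraic category the relation between definable and algebraic groups is governed by two theorems of Hrushovski and Pillay. Every Nash group is locally Nash isomorphic to a real algebraic group (Theorem A of \cite{HP1}), and a connected affine Nash group is isogenous to the identity component of one \cite{HP2}. In \cite{HP2} they propose describing all semialgebraic groups in terms of algebraic groups and a few basic constructions. Global results of this kind are in \cite{Barriga} for definably compact groups and in \cite{BEP} for commutative groups.

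All of this work depends on the algebraicity of semialgebraic functions, which turns a definable group law into a group configuration in an algebraically closed field. With the exponential present that step is not available. General o-minimal results describe the simple and the linear groups \cite{PPS1,PPS2}, the definably compact groups up to elementary equivalence \cite{HPP}, and the Lie groups having a definable copy \cite{COP}. They do not identify even the one-dimensional groups of $\R_{\exp}$ up to definable local isomorphism. Here we extend both theorems of Hrushovski and Pillay to the exponential field. The algebraic groups have to be replaced by the following ones.

Algebraic groups are connected and defined over the base field $R$ unless we say otherwise. We call one {\em split} if it is isomorphic to some $\Ga^m\times\Gm^n$. If $R\models T_{\exp}$ and $T$ is split, then $\exp:\Lie T\to T(R)^0$ is a definable isomorphism.

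\begin{Definition}\label{standard}
Let $R\models T_{\exp}$ and let $H$ be an algebraic group. An elementary character of $H(R)^0$ is an $R$-linear combination of algebraic homomorphisms to $\Ga$ and logarithms of algebraic homomorphisms to $\Gm$. A standard group is a quotient $C/N$, where $C$ is the identity component of the common kernel of finitely many elementary characters of some $H(R)^0$, and $N\leq C$ is the exponential of a linear subspace of the Lie algebra of a split central subgroup of $H$.
\end{Definition}

The main result is Theorem \ref{main}. It attaches to each definably connected group $G$ in a model of $T_{\exp}$ a standard group $S$, unique up to isogeny, and a definable finite-to-one map $G\to S$ which is a local isomorphism at the identity and is multiplicative up to finitely many central errors. Such errors do occur, as addition modulo $1$ on $[0,1)$ shows; we do not try to list all the possible ones. It follows that a one-dimensional group is locally the line, the circle or an elliptic curve, and that a torsion-free group is determined by its Lie algebra. On the other hand there is a commutative two-dimensional group which does not embed, even locally, in any algebraic group (Example \ref{example}).

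Section 2 contains the local part of the argument, for a wider class of o-minimal structures, and section 3 the global part. In section 4 we show that for affine groups over $\R$ the map can be replaced by an isogeny. In section 5 we show that the local theorem breaks down when the dilogarithm is added.

The closest precedent for the form of the answer is the theorem of Blossier, Martin-Pizarro and Wagner \cite{BMW} that groups interpretable in a collapsed green field are isogenous to central quotients of definable subgroups of algebraic groups. Their methods belong to stability theory. We use no group configuration. Instead we compare the differentials of definable functions with K\"ahler differentials, and prove that closed invariant forms on a definable group come from closed algebraic forms (Proposition \ref{key}). This kind of comparison goes back to Ax \cite{Ax1,Ax2}, and Lemmas \ref{flat}, \ref{alb}(ii) and \ref{ax} are versions of his arguments. For recent applications of related ideas to integration in finite terms see \cite{JK}.

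\vspace{2mm}
\noindent
We turn to the preliminaries. Let $R$ be an o-minimal expansion of a real closed field. Definable means definable with parameters from $R$. An {\em isogeny} is a surjective definable homomorphism with finite kernel, and two groups are {\em isogenous} if a third has an isogeny onto each. We use the Lie theory of definable groups and homogeneous spaces from \cite{Pillay} and section 2 of \cite{PPS1}. The left Maurer--Cartan form of any definable group $X$ is written $\mu$, so that
\begin{equation}\label{mc}
\mu(xy)=\Ad(y)^{-1}\mu(x)+\mu(y).
\end{equation}
A definable map with zero differential on a definably connected manifold is constant. This gives:

\vspace{2mm}
\noindent
(L) Let $Y\leq X$ be definable. A definable $C^1$ map from a definably connected manifold to $X$, along which $\mu$ takes its values in $\Lie Y$, has image in one left coset of $Y$. Two maps along which $\mu$ is the same differ by a left translation.

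\vspace{2mm}
The {\em hull} of a subalgebra $\fk$ of the Lie algebra of an algebraic group is the smallest algebraic subgroup $H$ with $\fk\subseteq\fh$. One has $[\fk,\fk]=[\fh,\fh]=\Lie[H,H]$. (See \cite[\S7]{Borel}; linearity of the ambient group is not needed.)

Fix a saturated elementary extension of $R$. A {\em field of germs} is the definable closure $K=R\langle a\rangle$ of $R$ and a finite tuple $a$. It is an elementary extension of $R$. Let $x=(x_1,\dots,x_n)$ be a basis of $K$ over $R$ in the sense of definable closure. Each element of $K$ is $f(x)$ for a definable $f$ which is as smooth as we like on a definable neighbourhood of $x$. So partial differentiation gives derivations of $K$. Let $\A_K$ be the $K$-space with basis $Dx_1,\dots,Dx_n$, that is, the space of germs at $x$ of definable $1$-forms, and write $D$ for exterior differentiation of such germs. This does not depend on $x$. If $\gamma\in X(K)$, then pulling back $\mu$ gives $\mu(\gamma)\in\A_K\otimes_R\Lie X$. It {\em takes its values} in a subspace $W$ if it lies in $\A_K\otimes_R W$. An identity between germs holds on a definable open cell containing $x$.

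We also have the K\"ahler differentials $\Omega_K=\Omega_{K/R}$, with exterior derivative $d$. There is an exact sequence
\[
0\longrightarrow N_K\longrightarrow\Omega_K\stackrel{\pi}{\longrightarrow}\A_K\longrightarrow0,\qquad \pi(df)=Df .
\]
For $K\subseteq L$ this sequence, tensored with $L$, embeds in the one for $L$. We need two remarks.

\vspace{2mm}
\noindent
(G1) If $f\in L$ and $Df\in L\A_K$, then $f\in K$. Indeed $f$ is locally constant in the variables of a basis of $L$ over $K$. In particular $Df=0$ only for $f\in R$.

\vspace{2mm}
\noindent
(G2) If $K_1,K_2\subseteq L$ are independent over $R$, then $L\A_{K_1}\cap L\A_{K_2}=0$ and $L\Omega_{K_1}\cap L\Omega_{K_2}=0$. The first is clear. For the second, the partial derivatives of $K_2$ extend to derivations of $L$ killing $K_1$, and their field of constants in $K_2$ is $R$. By the Wronskian criterion $K_1$ and $K_2$ are linearly disjoint over $R$.

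\begin{Fact}[\cite{Wilkie,Gabrielov,JW}]\label{implicit}
Let $R\models T_{\exp}$ and $\mathcal F=\{\exp\}$, or let $R$ be the real field expanded by a family $\mathcal F$, closed under differentiation, of analytic functions of one variable restricted to compact intervals. Every element of $K=R\langle x\rangle$ is a coordinate of a nonsingular solution $y\in K^m$ of $m$ equations which are polynomial over $R(x)$ in the $y_j$ and the $f(y_j)$, $f\in\mathcal F$.
\end{Fact}

Differentiating these equations shows that $\Omega_K$ is spanned by the $dx_i$ modulo the forms $d(f(u))-f'(u)\,du$, with $f\in\mathcal F$ and $u\in K$. So these forms span $N_K$.

\begin{Definition}
$R$ has closed relations if, for every field of germs $K$, the space $N_K$ is spanned by closed forms.
\end{Definition}

Models of $T_{\exp}$ have closed relations, since there $N_K$ is spanned by the forms $du-d(e^u)/e^u$. So do real closed fields, where $N_K=0$. So does the real field with any collection of restricted exponential, sine, power and Weierstrass functions: for example the relations for $y=u^r$ and $y=\wp(u)$ are multiples of $dy/y-r\,du/u$ and $du-dy/\wp'(u)$.

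The kernel of $\bigwedge^2\Omega_K\to\bigwedge^2\A_K$, taken modulo $\bigwedge^2N_K$, is $\A_K\otimes_KN_K$. For $\eta\in\Omega_K$ with $D\pi(\eta)=0$, let $\nabla\eta$ be the class of $d\eta$ in this space. For $\nu\in N_K$ we have $\nabla(f\nu)=Df\otimes\nu+f\nabla\nu$. Call $\nu\in N_K$ {\em flat} if $\nabla\nu=0$, and let $V_K$ be the $R$-space of flat forms.

\begin{Lemma}\label{flat}
The map $K\otimes_RV_K\to N_K$ is injective. So a set of flat forms spanning $N_K$ over $K$ spans $V_K$ over $R$. If $R$ has closed relations, then $N_K=K\otimes_RV_K$ and $V_K$ is the set of closed forms in $N_K$.
\end{Lemma}
\begin{proof}
Take a shortest relation $\sum f_iv_i=0$ among $R$-independent flat forms, with $f_1=1$. Applying $\nabla$ gives $\sum Df_i\otimes v_i=0$. By minimality all $Df_i$ vanish, so $f_i\in R$, a contradiction. The rest follows, as closed forms in $N_K$ are flat.
\end{proof}

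Let $k$ be any field between $R$ and a field of germs, $A$ a commutative algebraic group, and $\gamma\in A(k)$. The locus $Z$ of $\gamma$ over $R$ is geometrically irreducible and has an $R$-point. The subgroup {\em generated} by $\gamma$ is the algebraic subgroup generated by $Z-Z$; it contains a translate of $\gamma$ by an $R$-point. We identify a linear form $\theta$ on $\Lie A$ with an invariant differential form. Then $\gamma^*\theta\in\Omega_k$ is closed, and $\pi(\gamma^*\theta)=\theta(\mu(\gamma))$.

\begin{Lemma}\label{alb}
(i) Every closed $\eta\in\Omega_k$ equals $\gamma^*\theta$ for some $A$, $\theta$ and $\gamma\in A(k)$ generating $A$.
\newline
(ii) If $\gamma^*\theta=0$, then $\theta$ vanishes on the subgroup generated by $\gamma$.
\end{Lemma}
\begin{proof}
(i) This is the theory of generalized Albanese varieties \cite{FW}, and we recall the reason. The form $\eta$ is regular on a smooth affine variety $U$ over $R$, with an $R$-point, whose function field lies in $k$. The map from $U$ to its semiabelian Albanese variety $B$ induces an isomorphism on $H^1_{dR}$. As $U$ is affine, the map lifts to the universal vector extension of $B$, on which every class in $H^1_{dR}(B)$ is represented by an invariant form \cite[10.1]{Deligne}. What is left of $\eta$ is exact, and is accounted for by a factor $\Ga$. Finally translate $\gamma$ and pass to the subgroup it generates.

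(ii) For large $n$ the alternating sum maps $Z^{2n}$ dominantly to this subgroup. The pullback of $\theta$ is an alternating sum of copies of $\theta|Z$, so is zero, and the characteristic is $0$.
\end{proof}

\section{Local algebraicity}

In this section $R$ is an o-minimal expansion of a real closed field with closed relations.

\begin{Theorem}\label{local}
Let $G$ be a definable group. Then there are an algebraic group $H$, a definable local subgroup $C$ of $H(R)$, and a definable local homomorphism from $C$ to $G$ with surjective differential.
\end{Theorem}

We will write the Maurer--Cartan form of $G$ as the image of that of an algebraic group under a homomorphism of Lie algebras, and then integrate the graph of this homomorphism. We start with the integration.

A {\em leaf} of a subalgebra $\fk\subseteq\Lie X$ is a definable $C^1$ submanifold of $X$, of dimension $\dim\fk$, along which $\mu$ takes its values in $\fk$. Left translates of leaves are leaves, and a definable local subgroup is a leaf of its Lie algebra near $1$. Conversely a definably connected leaf $Y$ through $1$ is a local subgroup. Indeed $Y$ normalizes $\fk$ by (L), so the map $(y,z)\mapsto y^{-1}z$ on $Y\times Y$ has constant rank $\dim\fk$, and therefore takes a neighbourhood of $(1,1)$ into $Y$. Thus a homomorphism of Lie algebras is the differential of a definable local homomorphism exactly when its graph has a leaf. By the rank theorem, having a leaf is preserved under images and preimages by surjective definable homomorphisms.

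\begin{Lemma}\label{leaf}
Let $K$ be a field of germs and $\gamma\in X(K)$. The smallest subalgebra $\fk$ in which $\mu(\gamma)$ takes its values has a leaf.
\end{Lemma}
\begin{proof}
Write $\gamma=g(x)$, where $g$ is a definable $C^1$ map on an open cell $U$ along which $\mu$ takes its values in $\fk$. After a left translation $g$ takes the value $1$, so $g(U)$ normalizes $\fk$ by (L). For a word $u=(u_1,\dots,u_m)\in U^m$ put $g(u)=g(u_1)\cdots g(u_m)$. Let $E_u$ be the image of the tangent space of $U^m$ at $u$ under the pullback of $\mu$. By (\ref{mc}),
\[
E_{uv}=\Ad(g(v))^{-1}E_u+E_v\subseteq\fk .
\]
Call $u$ maximal if $\dim E_u$ is as large as possible, over all lengths. If $u$ is maximal and $v$ is arbitrary, then $uv$ is maximal and $E_v\subseteq E_{uv}=\Ad(g(v))^{-1}E_u$. If $v$ is also maximal we get $E_u=\Ad(g(v))E_v$. So all maximal words give the same space $E$, this space contains every $E_v$, and it is normalized by $g(v)$ for $v$ maximal.

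Near a maximal word $g$ has constant rank. Its image there is a submanifold $Y$ whose tangent spaces are the left translates of $E$. Since $Y$ lies in the normalizer of $E$, the space $E$ is a subalgebra. So $E=\fk$ and $Y$ is a leaf.
\end{proof}

\begin{Lemma}\label{rank}
Let $E_1,E_2,E_3$ be subspaces of a vector space, any two of which meet in $0$. If $s_i\in\bigwedge^2E_i$ and $s_1+s_2+s_3=0$, then each $s_i$ is $0$.
\end{Lemma}
\begin{proof}
The rank of each $s_i$ is the sum of the ranks of the other two.
\end{proof}

The next proposition is the heart of the paper.

\begin{Proposition}\label{key}
Let $P$ be a definably connected group and $\lambda$ a linear form on $\Lie P$ vanishing on brackets. Let $a$ be generic in $P$ over $R$, and $K=R\langle a\rangle$. Then $\lambda(\mu(a))=\pi(\eta)$ for some closed $\eta\in\Omega_K$.
\end{Proposition}
\begin{proof}
Choose $b$ generic in $P$ over $R$ with $tp(b/Ra)$ finitely satisfiable in $R$. Then $a$ and $b$ are independent. So $K_1=R\langle a\rangle$, $K_2=R\langle b\rangle$ and $K_3=R\langle ab\rangle$ are pairwise independent subfields of $L=R\langle a,b\rangle$. Put
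\[
\omega_1=\lambda(\mu(a)),\qquad\omega_2=\lambda(\mu(b)),\qquad\omega_3=-\lambda(\mu(ab)).
\]
Since $P$ is definably connected, $\lambda$ is $\Ad$-invariant, and (\ref{mc}) gives $\sum\omega_i=0$. Then $\sum D\omega_i=0$, so each $D\omega_i$ is zero by (G2) and Lemma \ref{rank}. Choose $\eta_i\in\Omega_{K_i}$ with $\pi(\eta_i)=\omega_i$. Their sum $\nu$ lies in $N_L=L\otimes_RV_L$. Hence
\begin{equation}\label{sum}
\nabla\eta_i\in\A_{K_i}\otimes_RV_{K_i},\qquad \sum_i\nabla\eta_i=\nabla\nu\in DL\otimes_RV_L .
\end{equation}
Let $Q$ be the $R$-space $\A_L/DL$, and $Q_i$ the image of $\A_{K_i}$ in it. By (G1), $Q_i=\A_{K_i}/DK_i$.

\vspace{2mm}
\noindent
{\em Claim.} $Q_1\cap Q_2=0$.
\newline
{\em Proof.} Let $x,y$ be bases of $K_1,K_2$. Suppose that $\alpha-\beta=Df(x,y)$, where $\alpha=\sum\alpha_jDx_j\in\A_{K_1}$ and $\beta\in\A_{K_2}$. The statement that $f(\cdot,y)$ is $C^1$ near $x$, with partial derivatives $\alpha_j$ at $x$, is a formula over $K_1$ satisfied by $y$. So it is satisfied by a tuple $y_0$ from $R$. Then $\alpha=Df(x,y_0)\in DK_1$, proving the claim.

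\vspace{2mm}
Let $t_i\in Q_i\otimes_RV_{K_i}$ be the image of $\nabla\eta_i$. By (\ref{sum}), $t_1+t_2+t_3=0$ in $Q\otimes_RV_L$. The projection to $(Q/Q_2)\otimes_R(V_L/V_{K_3})$ kills $t_2$ and $t_3$. By the claim and (G2) it is injective on $Q_1\otimes_RV_{K_1}$. So $t_1=0$. In the same way $t_2=0$, and then $t_3=0$.

Thus $\nabla\eta_i=\sum_jDf_{ij}\otimes v_{ij}$ with $f_{ij}\in K_i$ and $v_{ij}\in V_{K_i}$. Subtracting $\sum_jf_{ij}v_{ij}$ from $\eta_i$, we may assume that $\nabla\eta_i=0$. Now $\nu$ is flat, hence closed by Lemma \ref{flat}. So $\sum d\eta_i=0$, and by (G2) and Lemma \ref{rank} each $\eta_i$ is closed.
\end{proof}

\begin{Proposition}\label{present}
Let $G$ be definably connected. There are a definably connected group $P$ and a surjective definable homomorphism $q:P\to G$ with the following property. For every generic $p\in P$ there are an algebraic group $H$, a point $\gamma\in H(R\langle p\rangle)$, a subalgebra $\fc\subseteq\fh$ in which $\mu(\gamma)$ takes its values, and a surjective homomorphism $\Theta:\fc\to\fg$, such that $\Theta(\mu(\gamma))=\mu(q(p))$ and the graph of $\Theta$ has a leaf in $H(R)\times G$.
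\end{Proposition}
\begin{proof}
By Ado's theorem we may regard $\fg$ as a subalgebra of $\mathfrak{gl}_n(R)$. Let $H_0$ be its hull. Then $H_0$ normalizes $\fg$, and the centralizer $\fz$ of $\fg$ in $\fh_0$ is the centre of $\fh_0$. Let $P$ be the identity component of
\[
\{(a,h)\in G\times H_0(R):\Ad(a)=\Ad(h)|\fg\}.
\]
Its Lie algebra consists of the pairs $(\xi,\zeta)\in\fg\times\fh_0$ with $\xi-\zeta\in\fz$. So the first projection $q$ is onto $G$, and the map $(\xi,\zeta)\mapsto\xi-\zeta$ vanishes on brackets.

Let $p=(a,h)$ be generic. Apply Proposition \ref{key} and Lemma \ref{alb}(i) to each coordinate of this map, and take the product of the resulting groups. We get a commutative algebraic group $A$, a point $\delta\in A(R\langle p\rangle)$ and a linear map $\theta:\Lie A\to\fz$ with
\[
\mu(a)-\mu(h)=\theta(\mu(\delta)).
\]
Put $H=H_0\times A$, $\gamma=(h,\delta)$ and $\Theta(\zeta,\alpha)=\zeta+\theta(\alpha)$. Then $\Theta:\fh\to\fh_0$ is a homomorphism of Lie algebras and $\Theta(\mu(\gamma))=\mu(a)$. The smallest subalgebra of $\fh\times\fg$ in which $\mu(\gamma,a)$ takes its values is therefore the graph of the restriction of $\Theta$ to some $\fc$. It projects onto $\fg$ because $a$ is generic in $G$, and it has a leaf by Lemma \ref{leaf}.
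\end{proof}

Apply this to the identity component of the group in Theorem \ref{local}. A leaf of the graph of $\Theta$ through the identity projects immersively to $H(R)$. Near the identity it is thus the graph of a local homomorphism as required, and the theorem follows.

\section{Algebraicity of definably connected groups in $T_{\exp}$}

From now until the end of section 4, $R$ is a model of $T_{\exp}$. We write $\widetilde G$ for the o-minimal universal cover of $G$, a locally definable group \cite{EE,BO}. Over $\R$ it is the usual universal cover.

\begin{Theorem}\label{main}
Let $G$ be a definably connected definable group. There are a standard group $S$ and a definable finite-to-one map $\sigma:G\to S$ such that:
\newline
(i) $\sigma$ restricts to a local isomorphism at the identity;
\newline
(ii) $\sigma(x)\sigma(y)\sigma(xy)^{-1}$ takes finitely many values, all central in $S$;
\newline
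(iii) the local isomorphism extends to a locally definable homomorphism $\rho:\widetilde G\to S$, and $\Lambda=\rho(\pi_1(G))$ is central. If $\Lambda$ is finite, $\rho$ induces an isogeny $G\to S/\Lambda$.

Two standard groups are definably locally isomorphic if and only if they are isogenous. In particular $S$ is unique up to isogeny.
\end{Theorem}

We first determine the local subgroups of algebraic groups. Connected subgroups, quotients and connected finite covers of split groups are split. So each algebraic group $H$ has a smallest connected normal subgroup $H^\flat$ with split quotient. The differentials of elementary characters are exactly the linear forms on $\fh$ vanishing on $\Lie H^\flat$. The groups $C$ of Definition \ref{standard} thus correspond to the subspaces of $\fh$ containing $\Lie H^\flat$.

\begin{Lemma}\label{ax}
Let $K$ be a field of germs, and suppose $\gamma\in A(K)$ generates the commutative algebraic group $A$. If $\theta(\mu(\gamma))=0$, then $\theta$ vanishes on $\Lie A^\flat$.
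\end{Lemma}
\begin{proof}
The form $\gamma^*\theta$ is closed and lies in $N_K$. By Lemma \ref{flat} it is an $R$-linear combination of forms $du-d(e^u)/e^u$. So $\gamma^*\theta=t^*\tau$ for a split group $T$, a point $t\in T(K)$ and an invariant form $\tau$. Let $B\leq A\times T$ be generated by $(\gamma,t)$. It projects onto $A$, and $\theta-\tau$ vanishes on it by Lemma \ref{alb}(ii). Hence $\theta$ vanishes on $B_0=(B\cap A)^0$. Now $B/B_0$ maps to $T$ with finite kernel, so it is split, and so is its quotient $A/B_0$. Thus $A^\flat\subseteq B_0$.
\end{proof}

By a {\em subquotient} we mean a group $C/N$, where $N\trianglelefteq C$ are definably connected definable subgroups of some $H(R)$.

\begin{Lemma}\label{global}
If a subalgebra $\fk\subseteq\fh$ has a leaf in $H(R)$, and $B$ is its hull, then $\Lie B^\flat\subseteq\fk$. In a subquotient, every subalgebra with a leaf is the Lie algebra of a definable subgroup.
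\end{Lemma}
\begin{proof}
A definably connected leaf through $1$ lies in $B(R)$ by (L). Let $\gamma$ be a generic point of it. Then $\mu(\gamma)$ takes its values in $\fk$ and in no smaller subspace. As $B$ is the hull, the image of $\gamma$ generates $A=B/[B,B]$. A linear form on $\Lie B$ which kills $\fk$ also kills $\Lie[B,B]=[\fk,\fk]$, so comes from $A$. By Lemma \ref{ax} it kills $\Lie B^\flat$. This proves the first statement, and shows that $\fk$ is the Lie algebra of a definable subgroup of $B(R)$. For a subquotient $C/N$, apply this to the preimage of the subalgebra in $\Lie C$.
\end{proof}

Applied to the graph of a local isomorphism, the lemma shows that definably locally isomorphic subquotients are isogenous. The converse is clear, so we have the last assertion of the theorem.

\begin{Lemma}\label{normal}
Every subquotient has an isogeny onto a standard group $C/N$. We may take $C$ Zariski dense in $H$, with $\fn=\Lie N$ containing the Lie algebra of no nontrivial connected normal algebraic subgroup of $H$.
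\end{Lemma}
\begin{proof}
If $C$ is not dense, replace $H$ by its Zariski closure. If $\fn$ contains the Lie algebra of a nontrivial connected normal subgroup $M$, pass to the images of $C$ and $N$ in $(H/M)(R)$; this changes $C/N$ by an isogeny. Both steps lower $\dim H$, so we reach the two stated conditions. We check that $C/N$ is then standard.

By Lemma \ref{global}, $\Lie C$ contains $\Lie H^\flat$. The hull $B$ of $\fn$ is normalized by $C$, so $B$ and $B^\flat$ are normal in $H$. By Lemma \ref{global} again, $B^\flat$ is trivial, so $B$ is split. Let $U$ be its unipotent part. The subspace $\fn\cap\Lie U$ is the Lie algebra of a vector subgroup normalized by $C$, hence is zero. The connected group $H$ acts trivially on the torus $B/U$, so $[\Lie C,\fn]\subseteq\fn\cap\Lie U=0$. Therefore $B$ is central, and $N=\exp\fn$.
\end{proof}

The rest of the proof of Theorem \ref{main} has three steps. We construct a standard group from each generic type, show that a single one serves for all of them, and then patch. Let $q:P\to G$ be as in Proposition \ref{present}.

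\vspace{2mm}
\noindent
{\em Step I.} Let $p$ be generic in $P$, let $K=R\langle p\rangle$, and take $H,\gamma,\fc,\Theta$ from Proposition \ref{present}. Since $\Theta$ is the differential of a definable local submersion, both $\fc$ and $\ker\Theta$ have leaves. By Lemma \ref{global} they are the Lie algebras of definably connected groups $C$ and $N\trianglelefteq C$. Put $S_p=C/N$, and let $f_p:\fg\to\Lie S_p$ be the inverse of the isomorphism induced by $\Theta$. The graph of $f_p$ has a leaf. By (L), a left translate of $\gamma$ by an element of $H(R)$ lies in $C(K)$. Its image $s_p\in S_p(K)$ satisfies
\[
\mu(s_p)=f_p(\mu(q(p))).
\]
By Lemma \ref{normal} we may take $S_p$ to be standard.

\vspace{2mm}
\noindent
{\em Step II.} Fix one of the pairs $(S_p,f_p)$ and call it $(S,f)$. For any generic $p$, the map $ff_p^{-1}$ is the differential of a definable local isomorphism. By Lemma \ref{global} its graph is the Lie algebra of a definable subgroup $\Gamma\leq S_p\times S$, which projects onto $S_p$. Choose $s\in S(R\langle p\rangle)$ with $(s_p,s)\in\Gamma$. Then $\mu(s)=f(\mu(q(p)))$.

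So every generic point of $P$ lies in a definable open set carrying a definable $C^1$ map $s$ to $S$ with $s^*\mu=f\circ q^*\mu$. By compactness, finitely many of these sets cover $P$ up to a set of smaller dimension. Finitely many left translates of them then cover $P$, by Lemma 2.4 of \cite{Pillay}, and the equation is invariant under left translation. Now compose with a definable section of $q$, which is $C^1$ outside a set of smaller dimension, and translate again. We obtain a finite cover of $G$ by definably connected open sets $U_i$, with definable $C^1$ maps
\[
\sigma_i:U_i\to S,\qquad\sigma_i^*\mu=f\circ\mu .
\]

\noindent
{\em Step III.} Order the $U_i$ so that $1\in U_1$ and each later one meets an earlier one. Translate the $\sigma_i$ on the left so that $\sigma_1(1)=1$ and each later $\sigma_i$ agrees with an earlier one at some point. As $f$ is a homomorphism of Lie algebras, the function $y\mapsto\Ad(\sigma_i(y))\,f\,\Ad(y)^{-1}$ has zero differential. By induction on $i$,
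\begin{equation}\label{ad}
\Ad(\sigma_i(y))\,f=f\Ad(y)\qquad(y\in U_i).
\end{equation}
By (\ref{mc}) and (\ref{ad}), the maps $\sigma_i(x)\sigma_j(y)$ and $\sigma_k(xy)$ pull $\mu$ back to the same form wherever both are defined. So $\sigma_i(x)\sigma_j(y)\sigma_k(xy)^{-1}$ is locally constant. Being definable, it has finitely many values. By (\ref{ad}) they act trivially on $\Lie S$, so they are central.

Put $\sigma(x)=\sigma_i(x)$ for the least $i$ with $x\in U_i$. Each $\sigma_i$ is a local diffeomorphism, so $\sigma$ is finite-to-one, and we have (i) and (ii).

By (L), the left translates of the $\sigma_i$ are the sheets of a covering of $G$ which is trivial over each $U_i$. Its pullback to $\widetilde G$ is trivial. So $\sigma_1$ continues to a locally definable map $\rho:\widetilde G\to S$ with $\rho^*\mu=f\circ\mu$. The computations just made apply to $\rho$. Thus (\ref{ad}) holds for $\rho$, which shows that $\Lambda$ is central, and $\rho(x)\rho(y)\rho(xy)^{-1}$ is constant, hence equal to $1$. If $\Lambda$ is finite, the induced homomorphism $G\to S/\Lambda$ is definable on each $U_i$ and has bijective differential, so is an isogeny. This proves Theorem \ref{main}.

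\begin{Corollary}
A one-dimensional definable group is definably locally isomorphic to $(R,+)$, to $SO_2(R)$, or to $E(R)$ for an elliptic curve $E$.
\end{Corollary}
\begin{proof}
Take $S=C/N$ as in Lemma \ref{normal}. Then $\Lie[H,H]=[\Lie C,\Lie C]\subseteq\fn$, so $H$ is commutative. Let $\overline H$ be its quotient by its largest split subgroup. This is an extension of an abelian variety by an anisotropic torus, so it has no nontrivial split quotient. Hence $H^\flat$ maps onto $\overline H$, and $S$ maps onto $\overline H(R)^0$. If $\overline H$ is trivial, then $S\cong(R,+)$. Otherwise $\overline H$ is $SO_2$ or an elliptic curve, and the map is an isogeny.
\end{proof}

\begin{Corollary}
Let $G,G'$ be torsion-free definable groups. Every homomorphism $\fg\to\fg'$ is the differential of a definable homomorphism $G\to G'$. In particular $G$ and $G'$ are definably isomorphic if their Lie algebras are isomorphic.
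\end{Corollary}
\begin{proof}
By \cite{PS}, a torsion-free definable group is definably homeomorphic to some $R^n$, and its definable quotients are torsion-free. So $\Lambda$ is trivial and $G$ is isomorphic to a standard group $C/N$. Then $C$ is torsion-free, and so is its subgroup $H^\flat(R)^0$. Hence $H^\flat$ has no nontrivial abelian variety as a quotient and contains no nontrivial anisotropic torus. It follows that $H^\flat$, and with it $H$, is isomorphic to a group of upper triangular matrices over $R$.

The exponential of triangular matrices is definable, and it provides a leaf for every subalgebra; this is a first order statement true in $\R_{\exp}$. So the graph of $\fg\to\fg'$ has a leaf in $G\times G'$. By Lemma \ref{global} it is the Lie algebra of a definable subgroup. This subgroup projects onto $G$ with finite, hence trivial, kernel.
\end{proof}

\begin{Example}\label{example}
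Let $E$ be an elliptic curve with two $\mathbb Z$-independent $R$-points, and let $H$ be the corresponding extension of $E$ by $\Gm^2$. Let $N=\{(e^t,e^{\sqrt2t}):t\in R\}$. The two-dimensional commutative group $H(R)^0/N$ has no definable local homomorphism with injective differential to the $R$-points of an algebraic group.
\end{Example}
\begin{proof}
By independence, $H$ has no nontrivial homomorphism to $\Gm$, and it has none to $\Ga$. So $H^\flat=H$. Suppose there were such a map to $H'(R)$. Let $\fk$ be the Lie algebra of the graph of the composite local homomorphism from $H(R)$, and $B$ its hull. Then $B$ maps onto $H$, and so does $B^\flat$. Since $\Lie B^\flat\subseteq\fk$ and $\dim\fk=\dim H$, we get $\fk=\Lie B^\flat$. So $\Lie N=\fk\cap\fh$ is the Lie algebra of an algebraic subgroup of $\Gm^2$. This is impossible, as $\sqrt2$ is irrational.
\end{proof}

\section{The affine case}

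Here $R=\R_{\exp}$. A definable group is {\em affine} if it has a definable analytic embedding in some $\R^n$. The real points of an algebraic group are affine \cite[\S3.4]{BCR}. The counterpart of the main theorem of \cite{HP2} is:

\begin{Theorem}\label{affine}
A connected affine definable group is isogenous to a standard group. Any affine definable group has an isogeny onto a quotient of a definable subgroup of a real algebraic group, not necessarily connected, by a definable normal subgroup.
\end{Theorem}

As in \cite{HP2}, the point is to enclose the graph of the local isomorphism in a global definable set of the same dimension. There this comes from the Zariski closure. We use the following substitute.

\begin{Proposition}\label{continue}
Let $X$ be a connected real analytic manifold of dimension $n$, and $F$ an analytic immersion of $X$ in a real affine space. Suppose each point of $X$ has an open neighbourhood which $F$ embeds onto a definable set. Then $F(X)$ is contained in a definable set of dimension $n$.
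\end{Proposition}
\begin{proof}
We may assume that $x=(F_1,\dots,F_n)$ gives local coordinates on a dense open set. Let $k$ be the field of meromorphic functions generated over $\R$ by the $F_j$ and all their derivatives with respect to $x$. Let $p$ be a point where $x$ gives coordinates. Near $p$, the map $F$ is a definable analytic function of $x$. Choose a generic tuple $\xi$ infinitesimally close to $x(p)$. Evaluation at $\xi$ embeds $k$ in $K_p=\R\langle\xi\rangle$ as a differential field. By Fact \ref{implicit}, $F(\xi)$ lies in a field $\R(\xi,y,e^y)$ closed under the partial derivatives. So $k$ is finitely generated, say of transcendence degree $n+m$.

Let $N\subseteq\Omega_k$ be the annihilator of the partial derivatives; it has dimension $m$. Let $\bar k$ be an algebraic closure of $k$, and $W$ the real vector space of those elements of $\bar k\otimes_kN$ which can be written
\begin{equation}\label{elem}
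w=du+\sum_jc_j\,dy_j/y_j,\qquad u,y_j\in\bar k,\quad c_j\in\R.
\end{equation}
These forms are closed. By the proof of Lemma \ref{flat}, the closed forms in $\bar k\otimes_kN$ have dimension at most $m$ over $\C$. So $W$ is finite-dimensional.

\vspace{2mm}
\noindent
{\em Claim.} For each $p$, extend $k\to K_p$ to an embedding $\bar k\to K_p(i)$. Then $K_p\otimes_kN$ has a basis consisting of elements of $W$.
\newline
{\em Proof.} This is a subspace of $K_p\otimes_\R V_{K_p}$ stable under $\nabla$, that is, under differentiation of coordinates. A basis in reduced echelon form therefore has constant coordinates, so consists of closed forms. Write one of them as $w=\sum f_j\,dz_j$, with $z$ a transcendence basis of $k$. As $w$ is closed, each $f_j$ is killed by all derivations of $K_p$ over $k$. So $f_j$ lies in the algebraic closure $k'$ of $k$ in $K_p$. By Lemma \ref{alb}(i) for $k'$, and Lemma \ref{ax}, $w$ is the pullback of an invariant form by a $k'$-point of a split group. So $w$ has the shape (\ref{elem}), proving the claim.

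\vspace{2mm}
Fix a basis $w_1,\dots,w_r$ of $W$, with expressions (\ref{elem}), and a finite extension $k_1$ of $k$ containing all the $u$ and $y_j$ which occur. Choose a finite \'etale map $Y_1\to Y$ of smooth affine $\R$-varieties with function fields $k_1$ and $k$, such that the $F_j$ are regular on $Y$ and the $u$ and $y_j^{\pm1}$ are regular on $Y_1$. To $w_l$ associate the function
\[
I_l=\operatorname{Re}u+\sum_jc_j\log|y_j|
\]
on $Y_1(\C)$. It is definable, and its differential is $\operatorname{Re}w_l$. Put $I=(I_1,\dots,I_r)$.

The map $F$ extends to a connected complexification of $X$, and the elements of $k$ extend meromorphically. On the complement $X'$ of a proper analytic subset they define a holomorphic map $\iota:X'\to Y(\C)$. The pullback of $Y_1(\C)$ is a finite covering of the connected manifold $X'$. Each $w_l$ vanishes on it, because $w_l\in\bar k\otimes_kN$. Hence the values of $I$ above $\iota(X')$ form a finite set $\Phi$.

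Let $M\subseteq Y_1(\C)$ be the preimage of $Y(\R)$. It is a semialgebraic manifold of dimension $n+m$, locally diffeomorphic to $Y(\R)$. Let $Z$ be the set of points of $M$ at which $I\in\Phi$ and $I|M$ has rank at least $m$. Then $Z$ is definable and $\dim Z\leq n$.

Let $p\in X\cap X'$ be a point where $x$ gives coordinates. The embedding $k_1\to K_p(i)$ is a point of $M(K_p)$ above $\iota(\xi)$. Since $\iota$ is definable near $p$, the value of $I$ at this point is in $\Phi$. By the claim, the real span of the $w_l$ there contains $m$ independent real cotangent vectors of $Y$. So the point is in $Z(K_p)$. Regard $F$ as a regular map on $Y_1$. Then $F(\xi)$ belongs to the extension of $F(Z)$ to $K_p$, and so $F(p)$ is in the closure of $F(Z)$. Such $p$ are dense in $X$. So this closure, a definable set of dimension at most $n$, contains $F(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{affine}]
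Let $G$ be connected and affine, and take $S=C/N$, $\rho$ and $\Lambda$ from Theorem \ref{main}. The group
\[
X=\{(g,c)\in\widetilde G\times C:\rho(g)=cN\}
\]
is a connected Lie group of dimension $\dim G+\dim N$. Its natural homomorphism to the affine group $G\times H(\R)$ satisfies the hypotheses of Proposition \ref{continue}. So its image lies in a definable set $Z\subseteq G\times C$ of that dimension. Some fibre of $Z$ over $G$ has dimension at most $\dim N$, and therefore contains only finitely many cosets of $N$. But every fibre contains a different coset for each element of $\Lambda$. So $\Lambda$ is finite, and $G\to S/\Lambda$ is an isogeny. The fibre product of $G$ and $S$ over $S/\Lambda$ shows that $G$ and $S$ are isogenous.

For general affine $G$, put $\Delta=G/G^0$ and take an isogeny $G^0\to C/N'$ as above. A choice of coset representatives embeds $G$ definably in the wreath product $(G^0)^\Delta\rtimes\Delta$. This maps with finite kernel to $(C^\Delta\rtimes\Delta)/(N')^\Delta$, and $C^\Delta\rtimes\Delta$ is a definable subgroup of the real points of $H^\Delta\rtimes\Delta$.
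\end{proof}

\section{The dilogarithm}

We finish by showing that the hypothesis of Theorem \ref{local} cannot be dropped, even among classical special functions. For nonzero real functions $f,g$ put
\[
r(f\wedge g)=\log|f|\,Dg/g-\log|g|\,Df/f .
\]
Let $\ell$ be a primitive of $r(u\wedge(1-u))$ on $\R\setminus\{0,1\}$. Up to normalization this is the Rogers dilogarithm. Let $\R_{\rm dil}$ be the real field with the restrictions of $\log$ and $\ell$ to all compact intervals in their domains.

\begin{Proposition}
There is a commutative two-dimensional group definable in $\R_{\rm dil}$ for which the conclusion of Theorem \ref{local} is false.
\end{Proposition}
\begin{proof}
Multiplicative groups and Milnor $K$-groups will be tensored with $\Q$; for their basic properties see \cite[Chapter 7]{GS}. By Bloch \cite{Bloch} there are an elliptic curve $E$ over $\R$ and an element $\xi=\sum f_k\wedge g_k$ of $\bigwedge^2\R(E)^*$ whose class in $K_2(\R(E))$ has trivial tame symbols and nonzero regulator. In particular this class does not come from $K_2(\R)$.

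Let $x,y$ be the two tautological points of $E$ over $F=\R(E\times E)$, and let $h\in F(E)$ have divisor $(x+y)-(x)-(y)+(0)$. The reciprocity law for $\{\xi,h\}\in K_3(F(E))$ says that the class of $\xi(x+y)-\xi(x)-\xi(y)$ in $K_2(F)$ comes from $K_2(\R)$. So $\alpha=r(\xi)$ satisfies
\[
\alpha(x+y)-\alpha(x)-\alpha(y)=\sum_jq_j\,r(u_j\wedge(1-u_j)),\qquad q_j\in\Q,\ u_j\in F.
\]
Choose a real point $(x_0,y_0)$ at which all the functions occurring here are finite and nonzero. Near it the right side has a definable primitive. Let $L(t)$ be the analytic primitive of $\alpha(x_0+y_0+t)$, for $t$ in a small neighbourhood $U$ of $0\in E(\R)$, with $L(0)=0$. Then $L(s+t)-L_1(s)-L_2(t)$ is definable for suitable $L_1,L_2$. Subtracting its restrictions to $s=0$ and $t=0$, we see that $L(s+t)-L(s)-L(t)$ is definable near $0$. So the group law of $E(\R)^0\times\R$ is definable in the chart $(t,z)\mapsto(t,z+L(t))$ on $U\times\R$. Finitely many translates of this chart make it a definable group $G$, on which $Dz+DL$ is an invariant form.

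Suppose $G$ satisfies the conclusion of Theorem \ref{local}, with $H$ the hull of $\Lie C$. Our invariant form gives a linear form on $\Lie C$ killing brackets. It extends to such a form on $\fh$, that is, to a closed invariant algebraic form on $H$. Pull this back by a definable local section of $C\to G$ over $z=0$. We find that, for $e\in E$ generic and infinitesimally close to $x_0+y_0$, and $K=\R\langle e\rangle$, there is a closed $\eta_0\in\Omega_K$ with $\pi(\eta_0)=\alpha(e)$.

Let $O^*$ be the group of elements of $K$ with finite nonzero standard part. For $f\in O^*$ put $\phi_f=d(\log|f|)-df/f$, a closed form in $N_K$. The form
\[
\eta(f\wedge g)=\log|f|\,(dg/g-\phi_g)-\log|g|\,(df/f-\phi_f)
\]
lifts $r(f\wedge g)$. If $f$ and $g$ are algebraically dependent over $\R$, a direct computation gives $d\eta(f\wedge g)=-2\phi_f\wedge\phi_g$. Hence, for $u,1-u\in O^*$, the form $\psi_u=d(\ell(u))-\eta(u\wedge(1-u))$ is flat. By Fact \ref{implicit} the $\phi_f$ and $\psi_u$ span $N_K$, so by Lemma \ref{flat} they span $V_K$ over $\R$. Now $\eta(\xi(e))-\eta_0$ is flat. Applying $d$, we see that $\sum\phi_{f_k(e)}\wedge\phi_{g_k(e)}$ is a real combination of forms $\phi_u\wedge\phi_{1-u}$. By Lemma \ref{flat} this relation holds in $\bigwedge^2_\R V_K$.

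If $\sum c_j\,df_j/f_j$ is exact, then taking residues shows that $\sum f_j\otimes c_j=0$ in $(K^*/\R^*)\otimes_\Q\R$, as in \cite{Ax1}. So $f\mapsto\phi_f$ embeds $(O^*/\R^*)\otimes_\Q\R$ in $V_K$. Our relation therefore holds in $\bigwedge^2(O^*/\R^*)$ with real coefficients, and hence with rational ones. Thus $\xi(e)=\sum\{h_i,c_i\}$ in $K_2(K)$, with $c_i\in\R^*$.

This equation already holds over a finitely generated extension of $\R(e)\cong\R(E)$. Specialize to a finite extension and take the norm. We get $\xi=\sum\{h_i,c_i\}$ in $K_2(\R(E))$, with new $h_i$, and we may take the $c_i$ multiplicatively independent. As the tame symbols of $\xi$ vanish, every $h_i$ has zero divisor and is constant. So $\xi$ comes from $K_2(\R)$, a contradiction.
\end{proof}

\end{document}
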